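\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\D}{\mathsf{D}_{\mathrm{qc}}}
\newcommand{\DZ}[1]{\mathsf{D}_{\mathrm{qc},#1}}
\newcommand{\Db}{\mathsf{D}^b_{\mathrm{coh}}}
\newcommand{\QCoh}{\mathsf{QCoh}}
\newcommand{\RG}{\mathsf{R}\Gamma}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
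\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title[A criterion for compact generation]{A criterion for compact generation of derived categories of algebraic stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hall, Neeman and Rydh proved that $\D(X)$ is not compactly generated if a stabilizer of $X$ in positive characteristic contains $\Ga$. We show that there are exactly two further obstructions. This gives a necessary and sufficient condition for compact generation on every quasi-compact and quasi-separated algebraic stack, with no restriction on the stabilizers, the diagonal or the characteristic. The same condition is equivalent to the dualizability of $\D(X)$.
\end{abstract}
\maketitle

\section{Introduction}

In this article, a \emph{stack} is a quasi-compact and quasi-separated algebraic stack. For which stacks $X$ is the unbounded derived category $\D(X)$ compactly generated?

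For the classifying stack of an algebraic group $G$ over a field $k$, the answer is known. Compact generation fails exactly when $G$ is \emph{poor}, that is, when $k$ has positive characteristic and $G_{\bar k}$ contains $\Ga$ \cite[Thm.~A]{HR15}. In positive characteristic, $G$ is not poor exactly when $(G_{\bar k})^0_{\mathrm{red}}$ is semi-abelian. A point of a stack is \emph{poor} if its stabilizer is, and a stack with a poor point is \emph{poorly stabilized}. The main theorem of Hall, Neeman and Rydh \cite[Thm.~1.1]{HNR} rules out compact generation for all poorly stabilized stacks.

We determine the remaining obstructions. Let $p$ be a prime. We call $X$ \emph{$p$-separated} if, for every valuation ring $R\supseteq\F_p$ with fraction field $K$ and every $\xi\in X(R)$, the kernel of $\Aut(\xi)\to\Aut(\xi_K)$ has no element of order $p$. This is automatic when $X$ has separated diagonal. We write $X[1/n]$, $X_{(p)}$ and $X_\Q$ for the base changes to $\Z[1/n]$, $\Z_{(p)}$ and $\Q$.

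\begin{theorem}\label{T:main}
For a stack $X$, the following are equivalent.
\begin{enumerate}
\item $\D(X)$ is compactly generated.
\item For every closed $Z\subseteq|X|$ with quasi-compact complement, the category $\DZ{Z}(X)$ of complexes supported on $Z$ is generated by compact objects of $\D(X)$.
\item $\D(X)$ is dualizable as a presentable stable $\infty$-category.
\item Some compact object of $\D(X)$ has support $|X|$.
\item The following three conditions hold:
\begin{enumerate}
\item $X$ is not poorly stabilized;
\item $X$ is $p$-separated for every prime $p$; and
\item if $Y\to X$ is representable and of finite presentation and $Y$ has affine stabilizers, then $Y[1/n]$ has finite cohomological dimension for some $n\geq1$.
\end{enumerate}
\end{enumerate}
\end{theorem}

If $X$ has affine stabilizers, it suffices to take $Y=X$ in (c). For most stacks, (c) can be dropped.

\begin{corollary}\label{C:main}
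Let $X$ be a stack that has finitely presented inertia (e.g., is noetherian) or has finitely many residue characteristics (e.g., lies over a field).
\begin{enumerate}
\item $\D(X)$ is compactly generated if and only if (a) and (b) hold. In particular, it is compactly generated for every $\Q$-stack.
\item If $X$ has separated diagonal, then $\D(X)$ is compactly generated if and only if $X$ is not poorly stabilized. If in addition $X$ has affine diagonal, or is noetherian and affine-pointed in the sense of \cite{HNR}, then the same holds for $\mathsf{D}(\QCoh(X))$.
\end{enumerate}
\end{corollary}

The closest earlier results require affine stabilizers. Alper, Hall, Halpern-Leistner and Rydh \cite[Thm.~1.12]{AHHLR} proved that (1) is equivalent to (a) for stacks with affine diagonal whose closed points have positive characteristic. Stefanich \cite[Thm.~1.0.1]{Ste} proved that (3) is equivalent to (a) for noetherian stacks with affine stabilizers and separated diagonal, extending work of Drinfeld and Gaitsgory \cite{DG} in characteristic zero. Compact generation is also known for stacks with quasi-finite and separated diagonal \cite[Thm.~A]{HR17}, and for smooth stacks with quasi-affine diagonal in characteristic zero \cite[Thm.~A]{Hal}. A main point of Theorem~\ref{T:main} is that it allows non-affine stabilizers, which may degenerate in families, in every characteristic.

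One would like a criterion that involves only the stabilizers, or at worst points with values in local rings. No such criterion exists.

\begin{theorem}\label{T:examples}
\begin{enumerate}
\item There is a smooth one-dimensional Deligne--Mumford stack over $\F_p$ that satisfies (a) and (c), but not (b).
\item There is a stack $[\Spec A/\Ga]$ that satisfies (a) and (b), but not (c).
\item There are stacks $X$ and $X'$ with separated diagonals such that $X_{(p)}\cong X'_{(p)}$ for all $p$, and $\D(X)$ is compactly generated but $\D(X')$ is not.
\end{enumerate}
\end{theorem}

In particular, neither the separation hypothesis nor the noetherian hypothesis can simply be removed from Stefanich's theorem; compare the expectation in \cite[\S1]{Ste}.

\subsection*{Reduction of stabilizers}
The geometric input to Theorem~\ref{T:main} is the following result.

\begin{theorem}\label{T:reduction}
Let $X$ be a stack of finite type over $\Z$. There are representable morphisms of finite type
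\[ Y\to X''\to X'\to X \]
such that $X'\to X$ is a Nisnevich covering, $X''\to X'$ is proper and surjective, $Y\to X''$ is a torsor under a split torus, and every stabilizer of $Y$ maps to a unipotent group with finite kernel.
\end{theorem}

\subsection*{Dualizability}
Theorem~\ref{T:reduction} and a descent argument show that (5) implies (3). To pass from (3) to compact generation, we use Efimov's observation that a dualizable extension of compactly generated categories is compactly generated \cite[Prop.~3.3]{Efi}. This strategy is due to Stefanich, who applied it to ind-coherent sheaves. He noted that for $\D(X)$ it lacks compact generators on the formal completion of a stratum \cite[\S1]{Ste}. We construct the required generators in \S\ref{S:point}.

\section{Preliminaries}

We regard $\D(X)$ as a presentable stable $\infty$-category. The functors $f^*$, $f_*$ and $\otimes$ are derived, except in \S\ref{S:reduction}. A morphism is \emph{concentrated} if its base changes to affine schemes have finite cohomological dimension. This can be tested on a smooth presentation of the target, and it holds for representable morphisms. We use the following facts.
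\begin{itemize}
\item[(F1)] If $f$ is concentrated, then $f_*$ preserves colimits and satisfies flat base change and the projection formula. Hence $f^*$ preserves compact objects. Compact objects form a tensor ideal in the perfect complexes, and $\cO_X$ is compact if and only if $X$ has finite cohomological dimension \cite[\S\S2,4]{HR17}.
\item[(F2)] If $X$ has finite cohomological dimension, then its stabilizers in positive characteristic are linearly reductive. The converse holds if $X$ has affine stabilizers and either is a $\Q$-stack or has finitely presented inertia \cite[Thm.~C]{HR15}.
\item[(F3)] Every stack $X$ has an \emph{approximation}: $X=\varprojlim X_\lambda$, with $X_\lambda$ of finite type over $\Z$ and affine transition maps \cite{Ryd23}.
\item[(F4)] Let $Z$ be a closed substack of a noetherian stack, with complement $j$. Then $\cO_Z\otimes M=0$ if and only if $M\simeq j_*j^*M$. This is checked locally, using Koszul complexes.
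\end{itemize}
Conditions (a) and (b) pass from $X$ to every stack that is representable over $X$.

\begin{lemma}\label{L:approx}
Let $X=\varprojlim X_\lambda$ be an approximation and let $p$ be a prime. If $X$ has no poor points of characteristic $p$ (resp.\ is $p$-separated), then the same holds for $X_\lambda$ when $\lambda$ is large.
\end{lemma}
\begin{proof}
We may reduce modulo $p$. Let $S_\lambda\to X_\lambda$ and $S\to X$ be the pull-backs of a smooth affine presentation of some $X_0$. Let $H_\lambda\to S_\lambda$ and $H\to S$ be the pull-backs of the inertia stacks. The maps $H_\mu\to H_\lambda\times_{S_\lambda}S_\mu$ are closed immersions.

The set of poor points of $S_\lambda$ is constructible. Indeed, after a finite extension, a fiber of $H_\lambda$ contains either $\Ga$ or a semi-abelian subgroup of full dimension, and both possibilities spread out. The transition maps preserve these sets. If they are all non-empty, then compactness of the constructible topology gives a geometric point of $S$ with poor image in every $S_\lambda$. Its stabilizers in the $X_\lambda$ form a decreasing system of closed subgroups, which is eventually constant. So its stabilizer in $X$ is poor.

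Let $H[p]$ be the pull-back of the identity section along the $p$th power map. The identity section $S\to H[p]$ is a finitely presented monomorphism. By the valuative criterion, it is a closed immersion if and only if $X$ is $p$-separated. The same holds for $X_\lambda$. Now $H[p]=\varprojlim H_\lambda[p]$ with affine transition maps, and the identity sections are pull-backs of one another. Being a closed immersion therefore descends to some $\lambda$.
\end{proof}

Let $\cD$ be a presentable stable $\infty$-category. A \emph{family} $M$ in $\cD$ is a set of filtered diagrams $M_a\colon I_a\to\cD$. Put
\[ \delta(M)=\operatorname{cone}\Bigl(\colim_{(i_a)\in\prod I_a}\prod_aM_a(i_a)\to\prod_a\colim_{i\in I_a}M_a(i)\Bigr). \]
By \cite[\S1]{Efi}, each of the following is equivalent to the dualizability of $\cD$:
\begin{itemize}
\item $\delta(M)=0$ for every family $M$ (the axiom AB6);
\item $\cD$ is a localizing subcategory of a compactly generated category $\cT$, and the right adjoint $\rho\colon\cT\to\cD$ of the inclusion preserves colimits.
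\end{itemize}
By the second description, if $\D(X)$ is dualizable, then so is $\DZ{Z}(X)$ for $Z$ as in Theorem~\ref{T:main}(2). Also, compact objects of $\DZ{Z}(X)$ are always compact in $\D(X)$.

\begin{lemma}[{\cite[Prop.~3.3]{Efi}}]\label{L:glue}
Let $\cD$ be dualizable and let $\cD'\subseteq\cD$ be a localizing subcategory generated by compact objects of $\cD$. If $\cD/\cD'$ is compactly generated, then so is $\cD$.
\end{lemma}
\begin{proof}
Identify $\cD/\cD'\subseteq\cT/\cD'$ with the right orthogonals of $\cD'$. The functor $\rho$ restricts to a right adjoint of this inclusion, so a compact object $c$ of $\cD/\cD'$ is compact in $\cT/\cD'$. By Thomason's localization theorem \cite[Thm.~2.1]{Nee}, there is a compact $\tilde c\in\cT$ and a map $\tilde c\to c\oplus c[1]$ with cone in $\cD'$. Thus $\tilde c\in\cD$. These objects and $\cD'$ generate $\cD$.
\end{proof}

Call $F\in\D(X)$ \emph{admissible} if $\delta(F\otimes M)=0$ for every family $M$. Admissible objects form a thick tensor ideal, which contains $\cO_X$ if and only if $\D(X)$ is dualizable. Note that $\delta$ commutes with concentrated push-forwards and with tensoring by perfect complexes.

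\begin{lemma}\label{L:adm}
Let $f\colon Y\to X$ be concentrated.
\begin{enumerate}
\item $f_*$ preserves admissible objects.
\item If $f$ is affine, then $\D(Y)$ is dualizable if and only if $f_*\cO_Y$ is admissible.
\item If $Y$ has an $f$-ample line bundle $L$, then $f^*$ preserves admissible objects.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), we have $\delta(f_*F\otimes M)=f_*\delta(F\otimes f^*M)$. For (2), the functor $f_*$ is conservative and $f_*M$ is naturally a retract of $f_*\cO_Y\otimes f_*M$. For (3), we have
\[ f_*\bigl(L^{n}\otimes\delta(f^*F\otimes M)\bigr)=\delta\bigl(F\otimes f_*(L^{n}\otimes M)\bigr), \]
and the functors $f_*(L^n\otimes-)$, for $n\in\Z$, are jointly conservative.
\end{proof}

A \emph{Nisnevich covering} is an \'etale morphism, not necessarily representable, such that each residual gerbe of the target is the isomorphic image of one of the source \cite[\S3]{HR18}.

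\begin{proposition}\label{P:descent}
Let $X$ be a noetherian stack. Let $f\colon Y\to X$ be a torsor under a split torus, a concentrated Nisnevich covering, or a proper representable surjection. If $F\in\D(X)$ and $f^*F$ is admissible, then $F$ is admissible.
\end{proposition}
\begin{proof}
All objects $F\otimes f_*N=f_*(f^*F\otimes N)$ are admissible. In the first two cases, we show that $\cO_X$ lies in the thick tensor ideal generated by the image of $f_*$. For a torsor, $\cO_X$ is a summand of $f_*\cO_Y$. For a Nisnevich covering, there are open substacks $\emptyset=X_0\subseteq\dots\subseteq X_r=X$ and $Y_i\subseteq f^{-1}(X_i)$ such that $f_i\colon Y_i\to X_i$ is an isomorphism over $(X_i\setminus X_{i-1})_{\mathrm{red}}$ \cite[\S3]{HR18}. By (F4), the cone of $\cO_{X_i}\to f_{i*}\cO_{Y_i}$ is pushed forward from $X_{i-1}$. By induction, the push-forward of each $\cO_{X_i}$ lies in the ideal.

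Now let $f$ be proper. By Lemma~\ref{L:adm}(3) and noetherian induction, we may assume that $F|_Z$ is admissible for all closed substacks $Z\subsetneq X$. Then $F\otimes N$ is admissible for every coherent sheaf $N$ on such a $Z$. If $X$ is not integral, then $\cO_X$ is an extension of two such sheaves. So let $X$ be integral.

Choose a dense open $U$ on which $f_*\cO_Y$ is perfect with full support. Let $b\colon X'\to X$ be the blow-up of its reduced complement, with exceptional divisor $E$. The cone of $\cO_X\to b_*\cO_{X'}$ is bounded, coherent and zero on $U$. It therefore suffices to show that $F'=b^*F$ is admissible. Let $Q$ be the push-forward to $X'$ of the structure sheaf of $Y\times_XX'$. By Lemma~\ref{L:adm}, both $\cO_E\otimes F'$ and $Q\otimes F'$ are admissible.

Let $\Delta=\delta(F'\otimes M)$ for a family $M$ on $X'$. Since $\cO_E$ is perfect, $\cO_E\otimes\Delta=0$. Put $Q^\vee=\mathsf{R}\mathcal{H}om(Q,\cO)$. The evaluation map $Q^\vee\otimes Q\otimes\Delta\to\Delta$ factors through $\delta(Q^\vee\otimes Q\otimes F'\otimes M)=0$. Over $U$, where $Q$ is perfect, this map becomes a split epimorphism after tensoring with $Q$. Hence $(Q\otimes\Delta)|_U=0$, and so $\Delta|_U=0$. By (F4), $\Delta=0$.
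\end{proof}

\section{The obstructions}

We first adapt the proof of \cite[Prop.~3.1]{HNR} to dualizability. For affine stabilizers, a different argument is given in \cite{Ste}.

\begin{proposition}\label{P:poor}
If $\D(X)$ is dualizable, then $X$ is not poorly stabilized.
\end{proposition}
\begin{proof}
Suppose that there is a representable $\phi\colon B_k\Ga\to X$, where $k$ has characteristic $p$. In $\cT$, write $\cO_X$ as a filtered colimit of compact objects. Applying $\phi^*\rho$, we find one of them, $c$, such that $M=\phi^*\rho c\to k$ is non-zero on $\mathcal H^0$.

The category $\D(B_k\Ga)$ is left-complete \cite[Thm.~B.1]{HNR}, so $\bigoplus_{j\geq0}k[j]=\prod_{j\geq0}k[j]$. Thus any classes $\theta_j\in H^j(\Ga,k)$ define a map $\cO_X\to\bigoplus_j\phi_*k[j]$. Almost all of its components vanish on $c$, so almost all $\theta_j$ vanish on $M$. It follows that, for some $j$, every class in $H^j(\Ga,k)$ vanishes on $M$, and hence on $\tau^{\geq-j}M$.

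Representations of $\Ga$ are the modules over $R=k[x_1,x_2,\dots]/(x_1^p,x_2^p,\dots)$ in which each element is killed by almost all $x_i$. By \cite[Thm.~C.1]{HNR}, the map $\tau^{\geq-j}M\to k$ is represented by a map of complexes of such modules. Choose a finite-dimensional subcomplex $N$ such that $H^0(N)\to k$ is onto, and choose $x_i$ that kills $N$. Then $S=k[x_i]/(x_i^p)$ is a retract of $R$, and $N\to k$ splits over $S$. So the inflation of a non-zero class in $\Ext^j_S(k,k)$ does not vanish on $N$. This is a contradiction.
\end{proof}

\begin{proposition}\label{P:necessary}
If a compact object $C\in\D(X)$ has support $|X|$, then (a), (b) and (c) hold.
\end{proposition}
\begin{proof}
By (F1), the hypothesis passes to stacks representable over $X$. Since $\D(B_k\Ga)$ has no non-zero compact objects in positive characteristic \cite[Prop.~3.1]{HNR}, we obtain (a).

Suppose that (b) fails, so some $g\in\Aut(\xi)$ has order $p$ and $g_K=1$. We may assume that $R$ is henselian, with residue field $k$. Let $H$ be the automorphism group algebraic space of $\xi$. We claim that there is a finite free commutative $R$-group scheme $F$ with $F_K=\Z/p\Z$, and a homomorphism $F\to H$ that is trivial over $K$ and a monomorphism over $k$.

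If $g_k\neq1$, take $F=\Z/p\Z$. Otherwise, choose an affine scheme $H'$, \'etale over $H$, with a $k$-point $e$ above $1_k$. The powers of $g$ lift uniquely to sections of $H'$ through $e$. These sections are distinct over $K$ because $H'$ is affine. Their schematic union $F\subseteq H'$ is finite, free and local. Since $R$ is henselian, the product map $F\times_RF\to H$ lifts uniquely to a map to $H'$ through $e$. This lift factors through $F$, as it does so on the $p^2$ sections, which are schematically dense. The same applies to inversion, so $F$ is a group. Finally, $F_k\to H_k$ is a monomorphism because $F_k$ is infinitesimal and $H'\to H$ is unramified. This proves the claim.

Let $P$ be the pull-back of $C$ to $B_RF$, viewed as a complex over the finite free commutative $R$-algebra $\Lambda=\cO(F)^\vee$. It is perfect over $R$, hence pseudo-coherent over $\Lambda$. Since $B_kF_k\to X$ is representable, $P\otimes_Rk$ is perfect over $\Lambda\otimes_Rk$. Every maximal ideal of $\Lambda$ lies over that of $R$, so $P$ is perfect over $\Lambda$. But $B_KF_K\to X$ factors through $\Spec K$. Thus $P_K$ is a non-zero sum of shifts of the trivial $K[\Z/p\Z]$-module, which is not perfect. This proves (b).

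For (c), we may assume that $Y=X$. Let $J$ be the fiber of $\cO_X\to C\otimes C^\vee$. The map $\cO_X\to J^\vee$ vanishes after tensoring with $C^\vee$. So $\colim_m(J^\vee)^{\otimes m}$ is killed by $C^\vee$, and is therefore zero. By (F2), $\cO_{X_\Q}$ is compact, so some $\cO_X\to(J^\vee)^{\otimes m}$ vanishes on $X_\Q$. Cohomology of a bounded complex commutes with $-\otimes\Q$, so this map already vanishes on some $X[1/n]$. There, $\cO$ is a summand of the cone of $J^{\otimes m}\to\cO$. This cone is an iterated extension of the compact objects $J^{\otimes i}\otimes C\otimes C^\vee$, and (c) follows from (F1).
\end{proof}

\section{The case of a single point}\label{S:point}

Let $x$ be a point of a noetherian stack $X$, and let $\m$ be the ideal of its closure. Let $\cG_{x,n}$ be the localization of $V(\m^n)$ at its generic point. Thus $\cG_x=\cG_{x,1}$ is the residual gerbe. Let $r$ be the rank of $\m/\m^2$ on $\cG_x$. We first observe that a Koszul complex can be written down on a finite thickening.

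\begin{lemma}\label{L:koszul}
For all large $n$, the following holds. Let $W$ be a noetherian stack with one point, flat over $\cG_{x,n}$, and let $f\colon W\to X$ be the induced map. Suppose that there is a surjection $s\colon V\to\m\cO_W$ from a vector bundle of rank $r$. Then there is a non-zero $K\in\Db(W)$ such that $K\otimes f^*N$ is bounded for every $N\in\QCoh(X)$.
\end{lemma}
\begin{proof}
Let $A$ be the local ring of a smooth presentation of $X$ at a generic point of the fiber over $x$. Its maximal ideal is $\m A$, with minimal generators $t=(t_1,\dots,t_r)$. Let $K(t)$ be the Koszul complex. For large $n$, the subcomplex with terms $\m^{n-j}K(t)^{-j}$ is acyclic \cite[Ch.~IV, A.3]{Ser}. So the quotient $K_n(t)$ is a complex of $A/\m^nA$-modules that is perfect over $A$.

Put $K^{-j}=\bigwedge^jV/\m^{n-j}\bigwedge^jV$, with the Koszul differential of $s$. Then $\mathcal H^0(K)\neq0$. Let $\Spec B$ be a non-empty affine scheme, smooth over $W\times_X\Spec A$. It is faithfully flat over $W$ and flat over $A/\m^nA$. By Nakayama's lemma, lifts of the $t_i$ form a basis of $V|_B$. Hence $K|_B\cong K_n(t)\otimes_{A/\m^nA}B$. The restriction of $K\otimes f^*N$ to $B$ is therefore $(K_n(t)\otimes_AN_A)\otimes_{A/\m^nA}B$, which is bounded.
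\end{proof}

\begin{lemma}\label{L:chart}
Let $X$ be of finite type over $\Z$ or $\Q$, and let $x$ be a point that is not poor. There is a noetherian stack $W$ with one point and a concentrated morphism $f\colon W\to X$ with image $x$ such that:
\begin{enumerate}
\item $W$ has finite cohomological dimension, and vector bundles generate $\D(W)$;
\item push-forward along $W_{\mathrm{red}}\to\cG_x$ preserves $\Db$; and
\item there is a non-zero $K\in\Db(W)$ such that $K\otimes f^*N$ is bounded for every $N\in\QCoh(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a finite extension $k$ of the residue field of $x$ and a $k$-point of $\cG_x$, with stabilizer $G$.

Suppose that $k$ has positive characteristic. We use the deformation argument of \cite{AHR}. After enlarging $k$, there is a split torus $T\subseteq G$ such that $G/T$ is proper. The map $B_kT\to\cG_x$ is representable, proper, flat and a local complete intersection. Its cotangent complex $\mathbb L$ is perfect of amplitude $[-1,0]$, so $\Ext^2(\mathbb L,-)$ vanishes on $\QCoh(B_kT)$. By \cite[Thm.~1.4]{Ols}, the map extends to a flat representable $W\to\cG_{x,n}$ for any $n$. Since $B_kT$ has no higher cohomology, its vector bundles extend to $W$, and the identity of the pull-back of $\m/\m^2$ extends to a surjection $s$ as in Lemma~\ref{L:koszul}. The universal $T$-torsor also extends. Its total space is a nilpotent thickening of $\Spec k$, hence affine. So $W=[\Spec A/T]$, and (1)--(3) follow.

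Suppose that $k$ has characteristic zero. Let $x'$ be the induced $k$-point of $X'=X\times\Spec k$, so that $\cG_{x'}=B_kG$. Take $n$ and $r$ as in Lemma~\ref{L:koszul} for $(X',x')$. By deformation theory, $\Spec k\to B_kG$ extends to a smooth map $u\colon\Spec A\to\cG_{x',n}$. Here $A$ is a finite local $k$-algebra with maximal ideal $\m A$. Choose a surjection $s\colon A^r\to\m A$.

Let $G'$ be the automorphism group of these data. Its points over a $k$-algebra $B$ are the triples $(\sigma,\alpha,\tau)$, where $\sigma$ is a $B$-automorphism of $\Spec A_B$, $\alpha\colon u_B\simeq u_B\sigma$ is an isomorphism, and $\tau\colon\cO^r\simeq\sigma^*\cO^r$ is compatible with $s$. By Weil restriction along $A/k$, this is an algebraic group. Each $\sigma$ preserves $\m A_B$, and reducing $\alpha$ modulo $\m$ gives a homomorphism $G'\to G$.

This homomorphism is surjective. Indeed, since $u$ is smooth, every $g\in G(\bar k)$ lifts to a pair $(\sigma,\alpha)$ with $\sigma$ an endomorphism. As $\sigma^*(\m A)$ generates the maximal ideal, $\sigma$ is an automorphism. Any two minimal systems of generators differ by an invertible matrix, so $\tau$ exists.

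The kernel $U$ of $G'\to G$ is unipotent. Indeed, $G'$ acts through $G$ on $\m A/\m^2A\cong A^r/\m A^r$, so $U$ acts unipotently on $A\oplus A^r$. The kernel of this action consists of the automorphisms of $u$ that are trivial modulo $\m$. That group is filtered by subgroups of the vector groups $\operatorname{Lie}(G)\otimes\m^iA/\m^{i+1}A$.

Let $H\subseteq G'$ be the largest connected affine subgroup. It contains $U$, and $G'/H$ is proper by Chevalley's theorem. Put $W=[\Spec A/H]$. By construction, $u$ descends to a smooth map $W\to\cG_{x',n}$, and $s$ descends to $W$. Since $X'\to X$ is flat, Lemma~\ref{L:koszul} gives (3). The map $W\to X$ is concentrated by (F2). As $W\to B_kH$ is affine, (1) follows from (F2) and \cite[Thm.~A]{HR15}. Finally, $W_{\mathrm{red}}\to\cG_x$ factors as $B_kH\to B_k(H/U)\to\cG_x$, and the second map is proper and representable. Push-forward along the first is $U$-cohomology, which is computed by the finite Chevalley--Eilenberg complex. This gives (2).
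\end{proof}

\begin{proposition}\label{P:local}
Let $X$ be of finite type over $\Z$ or $\Q$, and let $a\colon Y\to X$ be an affine morphism such that $\D(Y)$ is dualizable. If a closed subset $Z\subseteq|X|$ has no poor points, then $\cD_Z=\DZ{a^{-1}Z}(Y)$ is compactly generated.
\end{proposition}
\begin{proof}
By noetherian induction, we may assume the result for all closed $Z'\subsetneq Z$. Let $\cD'\subseteq\cD_Z$ be generated by these $\cD_{Z'}$. If $Z$ is reducible, then $\cD'=\cD_Z$. So let $Z$ be integral, with generic point $x$ and residual gerbe $\iota\colon\cG_x\to X$.

Let $j\colon U\to X$ run over the complements of the subsets $Z'$, and put $L=\colim j_*j^*$. Then $LM=L\cO_X\otimes M$. Call $M$ \emph{local} if $M\simeq LM$, and use the same notation on $Y$. The quotient $\cD_Z/\cD'$ is the category of local objects of $\cD_Z$. By Lemma~\ref{L:glue}, it suffices to show that it is compactly generated.

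Consider the objects $Lj_*P$, where $U$ varies and $P\in\Db(U)$ is supported on $Z$. The functor $\Hom(P,-)$ commutes with uniformly bounded below filtered colimits, so every morphism between two such objects is defined over some $U$. Hence they form a triangulated subcategory. It contains $\iota_*N$ for every coherent $N$ on $\cG_x$, since $\iota_*N=LN_0$ for any coherent extension $N_0$ to $Z$.

Take $f\colon W\to X$ and $K$ from Lemma~\ref{L:chart}, and let $E$ be a vector bundle on $W$. By Lemma~\ref{L:chart}(2), we can write $f_*(K\otimes E)=Lj_*P_E$ with $P_E$ as above. By Lemma~\ref{L:chart}(3), $Lj_*P_E\otimes\cO_Z$ is bounded. Thus, over the local ring of a presentation at a generic point of the fiber over $x$, the complex $P_E$ has finite Tor-dimension. After shrinking $U$, it is perfect.

For local $M\in\cD_Z$, the projection formula gives
\[ \mathsf{R}\!\Hom(Lj_*a^*P_E^\vee,M)=\RG(X,Lj_*P_E\otimes a_*M)=\RG(W,K\otimes E\otimes f^*a_*M). \]
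By Lemma~\ref{L:chart}(1), this functor preserves coproducts, so $Lj_*a^*P_E^\vee$ is compact in $\cD_Z/\cD'$. If it vanishes for all $E$, then $K\otimes f^*a_*M=0$. Restricting to a field-valued point of $W$ gives $\iota^*a_*M=0$. Hence $\cO_Z\otimes a_*M=\iota_*\iota^*a_*M=0$, and $M=0$ by (F4).
\end{proof}

\section{Reduction of stabilizers}\label{S:reduction}

In this section, $X$ is of finite type over $\Z$ and functors are not derived. A \emph{connected presentation} is a smooth surjection $\pi\colon V\to X$ of finite type, with $V$ an algebraic space, whose fibers are geometrically connected. Connected presentations pull back along representable morphisms. An open subspace of $V$ is \emph{$X$-dense} if it meets every fiber. If $X$ is integral, then so is $V$. In that case, a \emph{modification} is a proper, representable and birational map to $X$ from an integral stack.

The first lemma is a variant of a construction in \cite[\S6]{LMB}.

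\begin{lemma}\label{L:connected}
There is a representable Nisnevich covering $X'\to X$ such that $X'$ has a connected presentation.
\end{lemma}
\begin{proof}
A smooth representable map $V\to X$ of finite type factors as $V\to\pi_0(V/X)\to X$, where the first map is smooth and surjective with geometrically connected fibers, and the second is \'etale and representable \cite[Thm.~2.5.2]{Rom}. Let $V$ be an affine presentation, and stratify $X$ so that $\pi_0(V/X)$ is finite \'etale of constant degree over each stratum.

For each degree $d$ that occurs, let $C_d\subseteq\mathbb A^d_\Z$ be the complement of the diagonals. The group $S_d$ acts freely on $(V/X)^d\times C_d$, so the quotient $V^{[d]}$ is an algebraic space, smooth over $X$. The geometric fiber of $\pi_0(V^{[d]}/X)$ at $x$ is $\pi_0(V_x)^d/S_d$. Over a stratum of degree $d$, the tuples with distinct entries define a section. Take $X'=\coprod_d\pi_0(V^{[d]}/X)$.
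\end{proof}

Next we recall a special case of the minimal subsheaves of \cite{RG,Ryd16}.

\begin{lemma}\label{L:content}
Let $\pi\colon V\to X$ be a connected presentation and let $e\colon J\to\pi^*H$ be a map of coherent sheaves. There is a smallest subsheaf $c(e)\subseteq H$, the \emph{content} of $e$, such that $e$ factors through $\pi^*c(e)$. It is unchanged on passing to an $X$-dense open. Given $g\colon X'\to X$ with $X'$ noetherian and a map $g^*H\to H'$ of coherent sheaves, the content of the induced map is the image of $g^*c(e)$ in $H'$.
\end{lemma}
\begin{proof}
By descent, we may assume that $X$ is affine and that some affine scheme \'etale over $V$ has a section $s$ over $X$. The infinitesimal neighborhoods $V^{(n)}$ of $s$ are finite locally free over $X$. Let $c\subseteq H$ be the sum of the images of the maps $J|_{V^{(n)}}\otimes_{\cO_X}\cO_{V^{(n)}}^\vee\to H$. This has the stated functoriality, and it lies in every subsheaf through which $e$ factors.

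It remains to show that $c=0$ implies $e=0$, as we can then pass to $H/c$. If $c=0$, then $e$ vanishes near $s$ by Krull's theorem. Every associated point of $\pi^*H$ is the generic point of a fiber, so it specializes to a point of $s$. Hence $e=0$. Finally, locally on $X$, we can choose $s$ inside any $X$-dense open.
\end{proof}

We will use the following consequence.
\begin{itemize}
\item[$(*)$] Let $J\subseteq\cO_V$ be an ideal whose content generates an invertible ideal $L$ on $X'$. Then $J$ and $L$ generate the same ideal on an $X'$-dense open of $V\times_XX'$.
\end{itemize}
Indeed, the induced map to $\pi^*L$ has content $L$, so it is non-zero on every fiber.

To remove abelian varieties from stabilizers, we use Alexeev's stack of principally polarized stable semiabelic pairs. It is proper over $\Z$ with finite diagonal \cite[Thm.~5.10.1]{Ale}, so it has a finite cover by a scheme \cite[Thm.~2.7]{EHKV}. We need only the following consequence.
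\begin{itemize}
\item[$(**)$] For each $g$, there is a proper $\Z$-scheme $M$ and a semi-abelian $M$-scheme $\cS$ acting on a proper $M$-scheme $P$, with this property. Every principally polarized abelian variety of dimension $g$ over an algebraically closed field $k$ is isomorphic to $\cS_m$ for some $m\in M(k)$ such that $P_m$ is an $\cS_m$-torsor.
\end{itemize}

\begin{proposition}\label{P:abelian}
Let $X$ be integral with a connected presentation $V\to X$. There is a proper representable surjection $Y\to X$ such that $Y$ is integral with affine generic stabilizer.
\end{proposition}
\begin{proof}
Let $G$ be the reduced identity component of the geometric generic stabilizer. By Chevalley's theorem and an isogeny, there is a surjection $G\to A$ with affine kernel, where $A$ is a principally polarized abelian variety. Write $A=\cS_m$ as in $(**)$. These data are defined over a finite extension $k$ of the generic residue field, and $B_kG$ is finite and flat over the generic residual gerbe. Replace $X$ by its normalization in $B_kG$, which is finite over $X$. Then replace it by the closure of the graph of $m$ in $X\times M$. Now the generic residual gerbe is $X_\eta=B_kG$, and $m$ extends to $X\to M$.

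The map $G\to A$ defines an $A$-torsor $Q_\eta$ on $X_\eta$. It suffices to extend it, after a modification of $X$, to an $\cS$-torsor $Q$. Indeed, $Q\times^{\cS}P\to X$ is then proper and representable. Its generic fiber $[P_m/G]$ is integral with affine stabilizers, and we let $Y$ be the closure of this fiber.

Torsors under $A$ over a field have finite order. After composing $G\to A$ with multiplication by a positive integer, we may thus assume that $Q_\eta$ has a rational section over $V_\eta$. Since $V_\eta$ is smooth over $k$, this section is defined everywhere by Weil's extension theorem \cite[4.4, Thm.~1]{BLR}. Put $V_2=V\times_XV$. We obtain a rational $M$-map $\gamma\colon V_2\dashrightarrow\cS$ with
\[ \gamma(v,v')+\gamma(v',v'')=\gamma(v,v''). \]
It is defined above a dense open $U\subseteq X$ over which $\cS$ is abelian.

We claim that the closure $\Gamma\subseteq V_2\times_M\cS$ of the graph of $\gamma$ is proper over $V_2$. Let $R$ be a discrete valuation ring with fraction field $K$, and let $(v,v')\in V_2(R)$ have generic point above $U$. By the valuative criterion, we must show that $\gamma(v,v')\in\cS(R)$. Let $\mathcal N$ be the N\'eron model of $\cS_K$, so that $\mathcal N^0=\cS_R$ \cite[7.4, Prop.~3]{BLR}. The space $V_R=V\times_X\Spec R$ is smooth over $R$, so $\gamma(v,-)$ extends to a map $V_R\to\mathcal N$. This map sends the section $v$ to $0$, and the special fiber of $V_R$ is connected. Hence it lands in $\mathcal N^0$. Evaluating at $v'$ proves the claim.

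The proper birational map $\Gamma\to V_2$ is dominated by the blow-up of a non-zero ideal $J$ \cite[I.5.7.12]{RG}. Blow up $X$ along the content of $J$ for the connected presentation $V_2\to X$. By $(*)$, the map $\gamma$ is now defined on an $X$-dense open $\Omega\subseteq V_2$.

Put $V'=\mathrm{pr}_1(\Omega)$. The geometric fibers of $V\to X$ are irreducible, so the triples $(v,v',w)$ with $(v,w),(v',w)\in\Omega$ form a smooth cover of $V'\times_XV'$. On this cover, $\gamma(v,v')=\gamma(v,w)-\gamma(v',w)$ is a morphism. Since $\cS$ is separated, it descends to a cocycle on all of $V'\times_XV'$. This cocycle defines $Q$.
\end{proof}

The next proof flattens a coherent sheaf of functions on a presentation. This method is used in \cite[Thm.~3.1]{FG} to construct faithful vector bundles. Here we have no hypothesis on the diagonal or on the special stabilizers, so we first adjust the sheaf by its content.

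\begin{proposition}\label{P:bundle}
Let $X$ be integral with affine generic stabilizer and a connected presentation $\pi\colon V\to X$. There is a modification $X'\to X$ and a vector bundle on $X'$ on whose fibers all stabilizers act with finite kernel.
\end{proposition}
\begin{proof}
We may assume that $X$ is normal. Choose finitely many integral affine schemes $S$, smooth over $X$ and covering it, each with an integral affine scheme $W$ that is \'etale over $V_S$, surjects onto $S$, and has \'etale coordinates $t_1,\dots,t_d$ over $S$.

Let $X_\eta$ be the generic residual gerbe, and let $q\colon V^\circ\to X_\eta$ be the restriction of $\pi$ to a dense affine open of $V_\eta$. The map $q$ is affine, because the generic stabilizer is. So the function field $k(W)$ is finite over the fraction field of $q_*\cO\otimes k(S)$. Hence there is a vector bundle $F\subseteq q_*\cO$ on $X_\eta$ such that, on each chart, each $t_i$ satisfies a non-trivial relation
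\begin{equation}\label{E:relation}
\textstyle\sum_ja_{ij}t_i^j=0,\qquad a_{ij}\in F\otimes k(S).
\end{equation}

Extend $F^\vee$ to a torsion-free coherent sheaf $H$ on $X$. Evaluation of functions is a rational section of $\pi^*H$, so it gives a map $e\colon J\to\pi^*H$ for a non-zero ideal $J\subseteq\cO_V$. Since $F\to q_*\cO$ is injective, $c(e)=H$ generically. Using a blow-up and a Grassmannian, choose a modification $X'$ on which the content of $J\subseteq\cO_V$ generates an invertible ideal $L$, and the pull-back of $c(e)$ modulo torsion is a vector bundle $H'$.

By $(*)$ and Lemma~\ref{L:content}, $e$ induces a map $\pi^*L\to\pi^*H'$ with content $H'$ on an $X'$-dense open $\Omega\subseteq V\times_XX'$. Put $E=L\otimes H'^\vee$. Then $E$ extends $F$, and evaluation extends to a map $\pi^*E|_\Omega\to\cO_\Omega$. Since contents commute with base change, $E_x\to\Gamma(\Omega_x,\cO)$ is injective for every field-valued point $x$ of $X'$.

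Every point of $X'$ is the center of a map $\Spec R\to S\times_XX'$, where $S$ is one of our charts and $R$ is a valuation ring of $k(S)$. Let $x$ be the resulting point with values in the residue field of $R$. Rescale each relation \eqref{E:relation} so that its coefficients lie in $E_R$ and do not all vanish in $E_x$. By flatness, the relation holds on the preimage of $\Omega$ in $W_R$. Its restriction to a component of $W_x$ is a non-trivial relation, by the injectivity above.

The $t_i$ form a transcendence basis on that component. Hence the function field of $\Omega_x$ is algebraic over the subfield generated by $E_x$. In other words, the map $\Omega_x\to E_x^\vee$ is generically quasi-finite. It is equivariant for the stabilizer of $x$, which acts freely on $\Omega_x$ because $\Omega$ is an algebraic space. So the kernel of the action on $E_x$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:reduction}]
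Take $X'$ from Lemma~\ref{L:connected}. Apply Propositions~\ref{P:abelian} and~\ref{P:bundle} in turn to its reduced irreducible components. We obtain a proper representable cover of $X'$ with a vector bundle $E$ on which all stabilizers act with finite kernel. Adding trivial summands, we may assume that $E$ has constant rank. Let $X''$ be the bundle of complete flags in $E$, and let $Y\to X''$ be the torsor of trivializations of the graded pieces. The stabilizers of $Y$ act on $E$ by unitriangular matrices.
\end{proof}

\section{The general case}

We begin with the step that uses condition (b).

\begin{lemma}\label{L:qfinite}
Let $X$ be a noetherian $\Z_{(p)}$-stack with quasi-finite diagonal. If $X$ is $p$-separated, then $\D(X)$ is dualizable.
\end{lemma}
\begin{proof}
By \cite[Thm.~4.1]{HR18}, there is a Nisnevich covering $W\to X$ with separated diagonal such that $W$ has a finite flat cover by an affine scheme. In particular, $W$ has finite diagonal. By Proposition~\ref{P:descent} and Lemma~\ref{L:adm}(3), $\D(W')$ is dualizable for every open $W'\subseteq W$.

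The relative inertia $I=I_{W/X}$ is an \'etale separated group of finite type over $W$. Let $B\subseteq|W|$ be the constructible set of points of characteristic $p$ at which $I$ has a geometric point of order $p$. We claim that $B$ is closed.

Any specialization of a point of $B$ is realized by a valuation ring $R\supseteq\F_p$, a point $\xi\in W(R)$, and an element $g\in I(\xi_K)$ of order $p$. Since $W$ has finite inertia, $g$ extends to an automorphism of $\xi$ with $g^p=1$. Its image in $X$ is trivial over $K$, and hence trivial because $X$ is $p$-separated. So $g$ is a section of $I$ over $R$. The identity section of $I$ is open, so $g$ is non-trivial at the closed point. This proves the claim.

The set $B$ contains no point at which $W\to X$ induces an isomorphism of residual gerbes. Thus $W\setminus B\to X$ is a Nisnevich covering. Its relative stabilizers are linearly reductive, so it is concentrated by (F2). Now apply Proposition~\ref{P:descent}.
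\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Clearly (2) implies (1). If (1) holds, then the supports of the compact objects cover $|X|$, since they detect the push-forward of every field-valued point. These supports are constructible, so finitely many of them suffice. This gives (4). By Proposition~\ref{P:necessary}, (4) implies (5). For the other two implications, fix an approximation $X=\varprojlim X_\lambda$.

(5)$\Rightarrow$(3). We first show that $\D(X_{(p)})$ is dualizable for each $p$. By Lemma~\ref{L:approx}, some $X_\lambda$ is $p$-separated and has no poor points of characteristic $p$. Let $Y\to X_\lambda$ be given by Theorem~\ref{T:reduction}. If $G$ is a geometric stabilizer of $Y$ in characteristic $p$, then $G^0_{\mathrm{red}}$ is semi-abelian and maps to a unipotent group with finite kernel. So $G$ is finite. Thus $Y_{(p)}$ is covered by two open substacks: the locus of finite stabilizers, and $Y_\Q$. The derived category of the first is dualizable by Lemma~\ref{L:qfinite}. That of the second is dualizable by (F2), Lemma~\ref{L:adm}(2) and Lemma~\ref{L:fcd}, applied to $\cO_Y\otimes\Q$. By Proposition~\ref{P:descent}, $\D(Y_{(p)})$ is dualizable, and then so is $\D((X_\lambda)_{(p)})$. Lemma~\ref{L:adm}(2) gives the claim.

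Next let $a\colon X\to X_0$ be one of the projections, and let $h\colon Y_0\to X_0$ be given by Theorem~\ref{T:reduction}. The stack $X\times_{X_0}Y_0$ has affine stabilizers. By (c), it has finite cohomological dimension after inverting some $n$. By Lemma~\ref{L:fcd}, the algebra $h^*a_*\cO_X[1/n]$ is admissible. By Proposition~\ref{P:descent}, so is $a_*\cO_X[1/n]$. Hence $\D(X[1/n])$ is dualizable.

By Lemma~\ref{L:adm}(2), the objects $\cO_X[1/n]$ and $\cO_X\otimes\Z_{(p)}$ are admissible on $X$. Tensoring $\cO_X$ with the exact sequence
\[ \textstyle 0\to\Z\to\Z[1/n]\to\bigoplus_{p\mid n}\Q/\Z_{(p)}\to0 \]
shows that $\cO_X$ is admissible.

(3)$\Rightarrow$(2). By Proposition~\ref{P:poor}, $X$ is not poorly stabilized. We may assume that $Z$ is the preimage of a closed subset of $X_0$. For each $p$, let $Z_p\subseteq Z$ be the set of points of characteristic $p$. By Lemma~\ref{L:approx} and Proposition~\ref{P:local}, the categories $\DZ{Z_p}(X)$ are compactly generated. They generate the kernel of $-\otimes\Q$ on $\DZ{Z}(X)$, and the quotient by this kernel is $\DZ{Z_\Q}(X_\Q)$. Since $\D(X_\Q)$ is dualizable by Lemma~\ref{L:adm}(2), the quotient is compactly generated by Proposition~\ref{P:local}, applied to $X_\Q\to(X_0)_\Q$. Lemma~\ref{L:glue} completes the proof.
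\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:main}]
We show that (a) implies (c). Let $Y$ be as in (c). If $X$ has finitely many residue characteristics, then some $Y[1/n]$ is a $\Q$-stack, and (F2) applies.

If $X$ has finitely presented inertia, then so does $Y$. On an affine presentation of $Y$, the inertia is then pulled back from a group of finite type over a finitely generated ring. So, for suitable $n$, every stabilizer of $Y[1/n]$ is smooth, and its number of components is invertible in its field. In positive characteristic, its identity component is affine and semi-abelian, hence a torus. The stabilizer is thus linearly reductive, and (F2) applies again.

The assertion about $\mathsf{D}(\QCoh(X))$ follows from \cite[Thms.~1.1(2) and 1.2]{HNR}. Under the stated hypotheses, that category is not compactly generated if $X$ is poorly stabilized, and it is equivalent to $\D(X)$ if the latter is compactly generated.
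\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:examples}]
For (1), let $H\to\mathbb A^1_{\F_p}$ be the line with $p$ origins, viewed as a quotient of the constant group $\Z/p\Z$. Its classifying stack, which also appears in \cite[\S5]{HR18} for $p=2$, satisfies (a) and (c). A generator of $H$ over the local ring at the origin violates (b).

For the other parts, let $G$ be a smooth separated group scheme of finite type over $\Z[1/N]$. For $p\nmid N$, let $H_p\subseteq G_{\F_p}$ be a subgroup with affine quotient. Put
\[ X(G,H_\bullet)=\varprojlim_{n\geq N}\Bigl(BG_{\Z[1/n!]}\sqcup\coprod_{p\leq n,\ p\nmid N}BH_p\Bigr). \]
The transition maps are affine, so this is a stack, affine over $BG$. Its base change to $\Z_{(p)}$ is $BG_\Q\sqcup BH_p$, where the second term is omitted if $p\mid N$.

For (2), take $N=1$, $G=\Ga$ and $H_p=\Z/p\Z$. Conditions (a) and (b) hold, and (c) fails for $Y=X$ by (F2).

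For (3), let $E$ be an elliptic curve over some $\Z[1/N]$, with fibers $E_p$. Let $0\to\Ga\to E^\natural\to E\to0$ be its universal vector extension, which is non-split on every fiber. The Verschiebung $v_p\colon E_p=E_p^{(p)}\to E_p$ kills $H^1(E_p,\cO)$, so it lifts to a homomorphism $E_p\to E^\natural_p$. This lift is a closed immersion, because $\ker v_p$ has order $p$ and the extension does not split. The quotient $\Ga/\ker v_p$ is affine. Put
\[ X=X(E,E_\bullet)\sqcup BE^\natural_\Q,\qquad X'=X(E^\natural,E_\bullet)\sqcup BE_\Q. \]
Then $X_{(p)}\cong X'_{(p)}$ for all $p$. The stack $X(E,E_\bullet)$ is a base change of $BE$, so $X$ has finitely presented inertia. By Corollary~\ref{C:main}, $\D(X)$ is compactly generated. On the other hand, let $Y$ be the pull-back of $B\Ga\to BE^\natural$ to $X(E^\natural,E_\bullet)$. It has affine stabilizers, and in every characteristic $p\nmid N$ its stabilizer is the non-trivial unipotent group $\ker v_p$. By (F2), $X'$ violates (c).
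\end{proof}

\appendix
\section{Finite cohomological dimension}

The following lemma is a variant of Hall's descendability results \cite{Hal}, with no hypothesis on the diagonal.

\begin{lemma}\label{L:fcd}
Let $X$ be of finite type over $\Z$, and let $\cB\in\D^{\leq0}(X)$ be a commutative algebra. If $\Spec_X\mathcal H^0(\cB)$ has finite cohomological dimension $d$, then $\cB$ is admissible.
\end{lemma}
\begin{proof}
Let $\pi\colon\Spec A\to X$ be a smooth presentation, and let $J$ be the fiber of $\cO_X\to\pi_*\cO$. By Lemma~\ref{L:adm}(1), $\pi_*\cO$ is admissible, and hence so is the cone of $J^{\otimes n}\to\cO_X$. It suffices to show that $\Hom(J^{\otimes n},\cB)=0$ for some $n$. Indeed, $J^{\otimes n}\otimes\cB\to\cB$ is then zero, so $\cB$ is a summand of an admissible object.

By flat base change and faithful flatness, $\pi^*J\otimes N$ lies in degrees $\geq1$ for every $A$-module $N$. Put $M=J^{\otimes n}$. Then $\pi^*M\otimes N$ lies in degrees $\geq n$.

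The bounded coherent objects of $\D^{\geq n}(X)$ are compact there, are closed under finite colimits there, and detect non-zero objects. So $M$ is a filtered colimit of such objects. The cohomology of $\pi^*M$ is countable, so we may take a sequence: $M=\colim_{i\in\mathbb N}M_i$ with $M_i\in\Db(X)$.

For $A$-modules $N$ and $I$, with $I$ injective, we have
\[ \colim_i\Hom_A\bigl(\Ext^q_A(\pi^*M_i,N),I\bigr)=H^{-q}\bigl(\pi^*M\otimes\Hom_A(N,I)\bigr). \]
This vanishes for $q>-n$. Embedding a given term in an injective $I$, we see that the inverse system $\Ext^q_A(\pi^*M_i,N)$ is pro-zero for $q>-n$.

Now let $N$ be a quasi-coherent $\mathcal H^0(\cB)$-module. The sheaves $\mathcal Ext^q(M_i,N)$ are then also such modules, so they have no cohomology above degree $d$. By the local-to-global spectral sequence, $\Ext^m(M_i,N)$ is pro-zero for $m>d-n$. The Milnor sequence gives $\Ext^m(M,N)=0$ for $m>d-n+1$. By left-completeness, $\cB=\varprojlim_j\tau^{\geq-j}\cB$, so $\Ext^m(M,\cB)=0$ for $m>d-n+2$. Take $n=d+3$.
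\end{proof}

\end{document}
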